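\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bC{\mathbb{C}}
\newcommand\bD{\mathbb{D}}
\newcommand\bS{\mathbb{S}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Principal part H\"older in the gradient]
{$C^{1+\alpha}$-regularity for nonlinear equations whose principal
part is H\"older continuous in the gradient: three dimensions versus four}
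\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniformly parabolic and elliptic equations
$\partial_tv+F(v,Dv,D^2v,t,x)+G(v,Dv,t,x)=0$ in which $F$ is only
H\"older continuous with respect to $Dv$, with an arbitrarily small
exponent. No convexity is assumed. In at most three space dimensions all
viscosity solutions belong to $C^{1+\alpha}_{\loc}$, and the Dirichlet
problem for quasilinear equations with H\"older coefficients is classically
solvable. Both statements fail in every dimension $d\ge4$, already for an
equation $a^{ij}(Dv)D_{ij}v=0$ with $a\in C^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bS$ be the space of symmetric $d\times d$ matrices with the operator
norm. Given continuous real-valued functions $F(u,p,X,t,x)$ and
$G(u,p,t,x)$, where $u\in\bR$, $p\in\bR^d$, $X\in\bS$, $(t,x)\in\bR^{d+1}$,
consider the equation
\begin{equation}\label{eq}
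\partial_tv+F(v,Dv,D^2v,t,x)+G(v,Dv,t,x)=0 .
\end{equation}
Here $D$ and $D^2$ are the gradient and the Hessian in $x$. As in
\cite{Kr}, time runs backward, so that data are prescribed at the terminal
time. Elliptic equations correspond to $F,G,v$ independent of $t$. The model
case is
\begin{equation}\label{model}
a^{ij}(Dv)D_{ij}v=0 .
\end{equation}
We write $B_r(x)$ for open balls and
$Q_r(t,x)=(t-r^2,t+r^2)\times B_r(x)$, omitting the center if it is the
origin.

\begin{definition}
A continuous function $v$ is a viscosity subsolution of \eqref{eq} in an
open set if $\partial_t\phi+F(v,D\phi,D^2\phi,t,x)+G(v,D\phi,t,x)\ge0$ at
every local maximum point of $v-\phi$, for every smooth $\phi$.
Supersolutions are defined symmetrically, and a solution is both. Other
differential inequalities for continuous functions are understood in the
same way.
\end{definition}

We ask whether solutions have H\"older continuous gradients when the
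principal part $F$ is merely H\"older continuous in $p$. The answer depends
on the dimension. It is positive for $d\le3$, whatever the H\"older
exponent, and negative for $d\ge4$.

Our starting point is the paper of Krylov \cite{Kr}. He constructs
$C^{1+\alpha}_{\loc}$ solutions in all dimensions with no Lipschitz
condition in $(v,Dv)$, but the gradient may enter only the lower order part
of the equation. A similar restriction is present in the earlier theory of
Wang \cite{Wa}, \'Swi\c{e}ch \cite{Sw}, and Crandall, Kocan, and
\'Swi\c{e}ch \cite{CKS}. Our results show that for $d\ge4$ this restriction
cannot be dropped, even if one wants only one regular solution. For $d\le3$
it can, provided that the coefficients are H\"older continuous.

When the principal part does depend on $Dv$, the classical H\"older estimate
for the gradient is due to Ladyzhenskaya and Ural'tseva \cite{LU}; see
\cite[Chapter 13]{GT}. It comes from differentiating the equation and needs
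Lipschitz coefficients, whereas the Schauder theory, which takes over
afterwards, needs only H\"older ones. For elliptic equations in the plane
there is no such mismatch, because of the estimate of Morrey and Nirenberg
for measurable coefficients (\cite{Ni}, \cite[Chapter 12]{GT}). For
parabolic equations in two space variables see Andrews \cite{An}. In
$\bR^3$ one cannot regard $a^{ij}(Dv(x))$ as just measurable: the examples
of Safonov \cite{Sa} and of Le, Sun, and Tran \cite{LST} rule out Lipschitz
and even $W^1_1$ estimates for such linear equations.

Proofs which avoid differentiating the equation were developed by Trudinger
\cite{Tr}, Caffarelli and Wang \cite{CW}, and Chen \cite{Ch}. Arguments that
compare a solution with its translates by doubling the variables pay the
square of the modulus of continuity of the coefficients, and so meet a
natural barrier at the exponent $1/2$. For $d\ge3$ we know of no earlier
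result for general equations \eqref{model} with exponent below $1/2$, and
of no earlier counterexample.

The borderline between three and four is familiar from the theorem of Han,
Nadirashvili, and Yuan \cite{HNY}: solutions of linear uniformly elliptic
equations in $\bR^3$ which are homogeneous of degree one are linear, while in
$\bR^4$ they need not be. That theorem does not give regularity, because no
monotonicity formula is available to make blow-up limits homogeneous. We
prove instead a Liouville theorem for all Lipschitz solutions. Our
counterexample uses the known function $(|y|^2-|z|^2)/(|y|^2+|z|^2)^{1/2}$
on $\bR^2\times\bR^2$, which appears in \cite{HNY} and in Mooney's work on
degenerate convex functionals \cite{Mo}. The additional observation is that
it solves a uniformly elliptic equation whose coefficients are H\"older
functions of the gradient alone.

\section{Main results}

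For $\kappa\in(1,2)$ put
$$
[v]_{C^\kappa(Q)}=\sup\frac{|v(t,x)-v(s,x)|}{|t-s|^{\kappa/2}}
+\sup\frac{|Dv(t,x)-Dv(t,y)|}{|x-y|^{\kappa-1}},
$$
the suprema being taken over points of the cylinder $Q$. If this is finite,
$Dv$ is also locally H\"older continuous in $t$.

Fix $\delta,\gamma\in(0,1]$ and $K,K_0\in(0,\infty)$. Let $\bS_\delta$
consist of the matrices with eigenvalues in $[\delta,\delta^{-1}]$, and let
$\cM^+(X)$ and $\cM^-(X)$ be the maximum and the minimum of $a^{ij}X_{ij}$
over $a\in\bS_\delta$. Denote by $\cF$ the set of functions $F(p,X)$ such
that $F(p,0)=0$ and
\begin{gather*}
\cM^-(X-Y)\le F(p,X)-F(p,Y)\le\cM^+(X-Y),\\
|F(p,X)-F(q,X)|\le K|p-q|^\gamma|X| .
\end{gather*}

\begin{assumption}\label{as}
For all $(u,t,x)$ we have $F(u,\cdot,\cdot,t,x)\in\cF$ and
$|G(u,p,t,x)|\le K_0(1+|p|^2)$.
\end{assumption}

\begin{theorem}\label{main}
Let $d\le3$ and $L,R_0\in(0,\infty)$. There are
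$\kappa=\kappa(d,\delta)\in(1,2)$ and
$\theta_0=\theta_0(d,\delta,K,\gamma,L)>0$ with the following property.
Suppose that Assumption \ref{as} holds and
$$
|F(u,p,X,t,x)-F(u',p,X,s,y)|\le\theta_0|X|
$$
whenever $|u-u'|+|t-s|+|x-y|\le R_0$. Then every viscosity solution of
\eqref{eq} in $Q_1$ which is Lipschitz in $x$ with constant $L$ satisfies
$$
[v]_{C^\kappa(Q_{1/2})}\le N(d,\delta,K,\gamma,L,K_0,R_0).
$$
\end{theorem}

Only $|p|\le L$ matters here, so local H\"older continuity in $p$ is enough.
The Lipschitz bound is automatic if the dependence on the other variables is
also H\"older.

\begin{theorem}\label{all}
Let $d\le3$, let Assumption \ref{as} hold, and let
\begin{equation}\label{holder}
|F(u,p,X,t,x)-F(u',p,X,s,y)|\le K(|u-u'|+|t-s|+|x-y|)^\gamma|X| .
\end{equation}
Then every bounded viscosity solution of \eqref{eq} in $Q_1$ satisfies
$$
\sup_{Q_{1/2}}|Dv|+[v]_{C^\kappa(Q_{1/2})}\le
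N\big(d,\delta,K,\gamma,K_0,\sup|v|\big).
$$
\end{theorem}

\begin{corollary}\label{cor}
In addition to the assumptions of Theorem \ref{all}, let $G$ be bounded. Let
$\Omega$ be a bounded $C^{1,1}$ domain and $\Pi=(0,T)\times\Omega$.

(i) For every $g\in C(\bar\Pi)$ equation \eqref{eq} has a viscosity solution
$v\in C^\kappa_{\loc}(\Pi)\cap C(\bar\Pi)$ equal to $g$ for $t=T$ and for
$x\in\partial\Omega$.

(ii) If $F=a^{ij}(u,p,t,x)X_{ij}$ and $G$ is locally H\"older continuous,
then all viscosity solutions are classical.

(iii) If, moreover, $a$ and $G$ do not depend on $t$, then for every
$g\in C(\partial\Omega)$ the problem
$$
a^{ij}(v,Dv,x)D_{ij}v+G(v,Dv,x)=0\ \text{ in }\Omega,\qquad
v=g\ \text{ on }\partial\Omega
$$
has a solution in $C^2(\Omega)\cap C(\bar\Omega)$.
\end{corollary}

These statements rest on the following Liouville theorem.

\begin{theorem}\label{liou}
Let $d\le3$ and $F\in\cF$. A viscosity solution of
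\begin{equation}\label{aut}
\partial_tu+F(Du,D^2u)=0
\end{equation}
in $\bR^{d+1}$ which is uniformly Lipschitz in $x$ is an affine function of
$x$ alone.
\end{theorem}

All four results are false in higher dimensions. For $d\ge4$ write
$x=(y,z,x'')\in\bR^2\times\bR^2\times\bR^{d-4}$ and
$$
U(x)=\frac{|y|^2-|z|^2}{(|y|^2+|z|^2)^{1/2}} .
$$

\begin{theorem}\label{counter}
Let $d\ge4$. There is an $\bS$-valued $a\in C^{1/3}(\bR^d)$ with
$I\le a\le6I$ such that $U$ is a viscosity solution of \eqref{model} in
$\bR^d$. In every bounded domain $\Omega$ it is the only viscosity solution
of class $C(\bar\Omega)$ with its boundary values. The same is true for
$\partial_tv+a^{ij}(Dv)D_{ij}v=0$ in $(0,T)\times\Omega$.

In particular, in the unit ball of $\bR^4$ the Dirichlet problem for
\eqref{model} with data $|y|^2-|z|^2$ has exactly one viscosity solution,
and it is not differentiable at the origin.
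\end{theorem}

\begin{remark}
Unlike \cite{Kr}, we do not allow coefficients that are only measurable in
$t$. We also do not decide whether mere continuity in $p$ suffices for
$d=3$, or what the critical H\"older exponent is for $d\ge4$.
\end{remark}

Here is an outline of the proof of Theorem \ref{liou}. First, in any
dimension, $u$ does not depend on $t$. Next, if $u$ is not affine, a
rescaling produces a nonaffine solution for which $|Du|$ attains its maximum,
say $1$, at a point near which $u$ is $C^1$. Let $e$ be the gradient there.
For Lipschitz coefficients the strong maximum principle would now give
$D_eu\equiv1$. We have only a weak substitute: the set $Z=\{Du=e\}$ has no
compact components. Both steps treat the translation vector as an additional
variable, an idea taken from Barles and Busca \cite{BB}.

The main step is to show that for $d=3$ the set $Z$ can only run in the
direction $e$. Near $Z$ the function $v=e\cdot x-u$ is monotone along $e$,
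and an approximate Harnack inequality shows that $D_ev$ is smaller than a
power of $|Dv|$ greater than one. So $v$ nearly depends on two variables
only. In the plane, critical points of nonconstant solutions are isolated
even for measurable coefficients (Bers and Nirenberg \cite{BN}). We prove a
version of this fact which tolerates the error, by an iteration in the manner
of Hartman and Wintner \cite{HW} carried out in quasiconformal coordinates.
(Flatness is used to obtain unique continuation, in a different way, in
\cite{AS}.) It follows that $Z$ contains a ray parallel to $e$, and this
forces $u$ to be affine. For $U$, by contrast, $Z$ is a ray transversal
to~$e$.

\section{Auxiliary results valid in all dimensions}

Unless stated otherwise, $N$ denotes constants depending only on
$d,\delta,K,\gamma$. We use the theorem on sums
\cite[Theorems 3.2 and 8.3]{CIL}, the stability of viscosity solutions under
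locally uniform limits, and the Krylov--Safonov estimates for viscosity
solutions (\cite[Chapter 4]{CC}, \cite{Wa}).

For $F\in\cF$ let $\cS(F,\theta,k)$ be the set of continuous $v$ with
$$
|\partial_tv+F(Dv,D^2v)|\le\theta|D^2v|+k
$$
in the viscosity sense. If $\theta\le\delta/2$, such $v$ satisfy the Pucci
inequalities with $\delta/2$ in place of $\delta$. The class $\cF$ is compact
under locally uniform convergence and is invariant under rotations,
translations in $p$, and $F\mapsto-F(-p,-X)$. If $v\in\cS(F,\theta,k)$, then
\begin{equation}\label{scale}
r^{-1}v(r^2t,rx)\in\cS(F_r,\theta,rk),\qquad F_r(p,X)=rF(p,X/r)\in\cF .
\end{equation}

\begin{lemma}\label{flat}
There are $\alpha=\alpha(d,\delta)\in(0,1)$ and
$\varepsilon_0=\varepsilon_0(d,\delta,K,\gamma)\in(0,\delta/2]$ such that, if
$v\in\cS(F,\varepsilon_0,k)$ in $Q_r$, $\ell=\ell(x)$ is affine, and
$\varepsilon:=r^{-1}\sup_{Q_r}|v-\ell|+rk\le\varepsilon_0$, then
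$$
\sup_{Q_{r/2}}|Dv-D\ell|+r^\alpha[v]_{C^{1+\alpha}(Q_{r/2})}\le N\varepsilon .
$$
\end{lemma}

\begin{proof}
Let $r=1$. Solutions of $\partial_tw+F_0(D^2w)=0$, with $F_0\in\cF$
independent of $p$, satisfy an interior $C^{1+2\alpha}$ estimate for some
$\alpha=\alpha(d,\delta)\in(0,1/2)$; see \cite{Wa} or
\cite[Proposition 5.4]{CKS}. Hence there is $\mu=\mu(d,\delta)\in(0,1/2)$
such that any such solution with $|w|\le1$ in $Q_1$ differs from an affine
function of $x$ by at most $\mu^{1+\alpha}/2$ in $Q_\mu$.

We claim that for some $\varepsilon_1\in(0,\delta/2]$ the conditions
$0<\eta\le\varepsilon_1$, $v\in\cS(F,\varepsilon_1,\varepsilon_1\eta)$, and
$|v-\ell|\le\eta$ in $Q_1$ imply $|v-\ell'|\le\eta\mu^{1+\alpha}$ in $Q_\mu$
for an affine $\ell'$. Otherwise take counterexamples with
$\varepsilon_1\to0$. The functions $(v_n-\ell_n)/\eta_n$ are bounded and
locally equicontinuous. They correspond to the operators
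$\eta_n^{-1}F_n(D\ell_n+\eta_np,\eta_nX)$, whose H\"older constants in $p$
are $K\eta_n^\gamma\to0$. A subsequence converges to a solution of an
equation $\partial_tw+F_0(D^2w)=0$, which is a contradiction.

By \eqref{scale} the claim can be iterated, $\eta$ being replaced by
$\mu^\alpha\eta$. Take $\varepsilon_0=\varepsilon_1^2/2$ and start with
$\eta=2\varepsilon/\varepsilon_1$ in $Q_{1/2}(t,x)$, for any
$(t,x)\in Q_{1/2}$. We find that $v$ is within $N\varepsilon s^{1+\alpha}$ of
an affine function of $x$ in $Q_s(t,x)$ for all $s\le1/2$. This is the usual
characterization of $C^{1+\alpha}$.
\end{proof}

From now on $\kappa=1+\alpha$.

\begin{lemma}\label{time}
Let $|\partial_tv|\le N_0|D^2v|+k$ and $|Dv|\le L$ in a neighborhood of
$[t,s]\times\bar B_r(x)$, where $L>0$. Then
$|v(t,x)-v(s,x)|\le Lr+(4N_0L/r+k)(s-t)$.
\end{lemma}

\begin{proof}
The maximum $m(\tau)$ of $v(\tau,y)-2L|y-x|^2/r$ over $y\in\bar B_r(x)$ is
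attained in the open ball and lies between $v(\tau,x)$ and $v(\tau,x)+Lr$.
Therefore $m'\ge-4N_0L/r-k$ in the viscosity sense. This bounds
$v(t,x)-v(s,x)$ from above. Now replace $v$ with $-v$.
\end{proof}

\begin{lemma}\label{double}
Let $u$ solve \eqref{aut} and let $\phi$ be smooth. If
$u(t,x)-u(s,y)-\phi(t-s,x-y)$ has a local maximum at some point, then
$\partial_t\phi=0$ and $D^2\phi\ge0$ at the corresponding point $(t-s,x-y)$.
\end{lemma}

\begin{proof}
Apply the theorem on sums in the variables $(t,x)$ and $(s,y)$, and keep the
spatial blocks of the resulting matrices. With $b=\partial_t\phi$ and
$p=D\phi$ we obtain $X,Y,B\in\bS$, where $B$ is as close to $D^2\phi$ as we
wish, such that
$$
b+F(p,X)\ge0\ge b+F(p,Y),\qquad
X\xi\cdot\xi-Y\zeta\cdot\zeta\le B(\xi-\zeta)\cdot(\xi-\zeta)
$$
for all $\xi,\zeta$. The gradient is the same in both inequalities. Since
$X\le Y$, we get $0\le F(p,X)-F(p,Y)\le-\delta\tr(Y-X)$, so $X=Y$. Taking
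$\xi=(1+\lambda)\zeta$ with small $\lambda$ of either sign gives $X=0$. Hence
$b=0$ and $B\ge0$.
\end{proof}

\begin{lemma}\label{stat}
A solution of \eqref{aut} in $\bR^{d+1}$ with $|Du|\le L$ does not depend
on~$t$.
\end{lemma}

\begin{proof}
By Lemma \ref{time}, $|u(t,x)-u(s,x)|\le NL|t-s|^{1/2}$. Suppose that $u$
depends on $t$. Then there are $\eta>0$ and $c>0$ such that, for all $A>0$,
$$
S:=\sup\big[u(t,x)-u(s,y)-A|x-y|^2-\eta(t-s)^2\big]\in[c,\infty).
$$
Fix $A$ with $L^2/(4A)<c$. Along a maximizing sequence $(t-s,x-y)$ stays
bounded. After translating, subtracting constants, and passing to a limit, we
obtain a solution of \eqref{aut} with the same bounds for which the supremum
equals $S$ and is attained. Lemma \ref{double} gives $t=s$ at the maximum
point. Then $S\le L^2/(4A)<c$, a contradiction.
\end{proof}

The next two lemmas concern the elliptic equation
\begin{equation}\label{ell}
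F(Du,D^2u)=0,\qquad F\in\cF .
\end{equation}
The first one adapts an argument used for infinity harmonic functions in
\cite{CEG}.

\begin{lemma}\label{segment}
Let $u$ solve \eqref{ell} in $\bR^d$, let $|Du|\le1$, $|e|=1$, and $h>0$.
Assume that $u(y)-u(y-he)=h$ or $u(y+he)-u(y)=h$. Then
$$
|u(x)-u(y)-e\cdot(x-y)|\le N|x-y|^2/h\qquad\text{for all }x .
$$
\end{lemma}

\begin{proof}
In the first case
$$
u(x)\le u(y-he)+|x-y+he|\le u(y)+e\cdot(x-y)+|x-y|^2/(2h).
$$
So $2r^2/h+u(y)+e\cdot(x-y)-u(x)$ is nonnegative in $B_{2r}(y)$, satisfies
the Pucci inequalities, and equals $2r^2/h$ at $y$. By Harnack's inequality
it is at most $Nr^2/h$ in $B_r(y)$. The second case is symmetric.
\end{proof}

\begin{lemma}\label{harnack}
Let $\sigma=\alpha\gamma/4$. Let $v$ solve \eqref{ell} in $B_{4r}(x_0)$, with
$D_dv\ge0$ and $|Dv|\le M\le\varepsilon_0$. Then
$$
\sup_{B_r(x_0)}D_dv\le N\inf_{B_r(x_0)}D_dv+NM^{1+\sigma}.
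$$
\end{lemma}

\begin{proof}
Let $r=1$, $x_0=0$, and let $e$ be the $d$th basis vector. The function
$w=v/M$ solves an equation $\tilde F(Dw,D^2w)=0$ with $KM^\gamma$ in place of
$K$. Also $|Dw|\le1$, and $[Dw]_{C^\alpha(B_2)}\le N$ by Lemma \ref{flat}.
Put $h=M^{\gamma/4}/10$ and, for $x\in B_3$,
\begin{gather*}
W(x)=w(x+he)-w(x)\ge0,\\
W^+(x)=\max_{|y-x|\le1/2}\big[w(y+he)-w(x)-|x-y|^2/h^2\big].
\end{gather*}
Define $W^-$ in the same way with a minimum and with $+|x-y|^2/h^2$. Then
$|W^\pm-W|\le h^2$, and the extrema are attained for $|y-x|\le h^2$.

Suppose that $W^+-\phi$ has a local maximum. The theorem on sums gives
$Y\le X$ with $|Y|\le6/h^2$, and $|p|,|q|\le1$, such that
$\tilde F(q,Y)\ge0\ge\tilde F(p,X-D^2\phi)$. Hence
$$
\cM^+(D^2\phi)\ge\tilde F(p,X)\ge\tilde F(p,Y)\ge-12KM^\gamma/h^2\ge-Nh^2 .
$$
Thus $\cM^+(D^2W^+)\ge-Nh^2$, and in the same way $\cM^-(D^2W^-)\le Nh^2$.
The weak Harnack inequality for $W^-+h^2$ and the local maximum principle for
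$W^+$ (\cite[Theorem 4.8]{CC}) give, for some $p_0>0$,
$$
\sup_{B_1}W\le N\|W\|_{L_{p_0}(B_2)}+Nh^2\le N\inf_{B_1}W+Nh^2 .
$$
Divide by $h$ and use $|W/h-D_dw|\le Nh^\alpha$ in $B_1$.
\end{proof}

\section{Unique continuation in three dimensions}

In this section $d=3$ and $x=(z,s)\in\bC\times\bR$. Let $\bD$ be the unit
disk and
$$
\Sigma_r=\{|z|\le r,\ |s|\le r\},\qquad\nu=\delta^2,\qquad
\sat(\xi)=\max(-1,\min(\xi,1)).
$$

\begin{theorem}\label{uc}
Let $v$ be a $C^1$ viscosity solution of \eqref{ell} near the origin, with
$D_3v\ge0$, $v(0)=0$, and $Dv(0)=0$. Assume that there are $c>0$ and points
$x_i=(z_i,s_i)\to0$ such that
\begin{equation}\label{zeros}
Dv(x_i)=0,\qquad|z_i|\ge c|x_i|>0 .
\end{equation}
Then $v=0$ in a neighborhood of the origin.
\end{theorem}

We deduce it from a decay estimate.

\begin{lemma}\label{decay}
There is $M_0=M_0(\delta,K,\gamma)>0$ with the following property. For
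$M\in(0,M_0]$ set
$$
\Lambda=\log(1/M),\qquad\rho=\Lambda^{-1/4},\qquad
\epsilon=\Lambda^{-\nu^2/16}.
$$
If the assumptions of Theorem \ref{uc} hold in a neighborhood of
$\Sigma_{1+8\rho}$ and $|Dv|\le M$ in $\Sigma_{1+8\rho}$, then $|Dv|\le M^2$
in $\Sigma_{1-\epsilon}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{uc}]
Choose $r_0>0$ so small that the assumptions hold near $\Sigma_{r_0}$ and
$|Dv|\le M_0$ in $\Sigma_{r_0}$. Let $\rho_j,\epsilon_j$ correspond to
$M_j=M_0^{2^j}$, and put $r_{j+1}=r_j(1-\epsilon_j)/(1+8\rho_j)$. By Lemma
\ref{decay} and \eqref{scale}, $|Dv|\le M_j$ in $\Sigma_{r_j}$. The sequences
$\rho_j,\epsilon_j$ decrease geometrically, so $\inf r_j>0$.
\end{proof}

The rest of the section is the proof of Lemma \ref{decay}. We take $M_0$ as
small as needed. By Lemma \ref{flat},
\begin{equation}\label{base}
|Dv(x)|\le NM|x|^\alpha\quad\text{in }\Sigma_{1+8\rho}.
\end{equation}

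We first replace $v_0(z):=v(z,0)$ by a function satisfying a two-dimensional
differential inequality. The error is measured by
$$
m(z)=\sup\{D_3v(x):|x-(z,0)|\le4\rho|z|\},\qquad z\in\bar\bD .
$$
Put $k=(1-\nu)/(1+\nu)$. We will use the following two standard facts, with
a number $q=q(\delta)>2$ so close to $2$ that also $q(1-\alpha)<2$.

\smallskip
(A) For $w\in W^2_q(\bD)$ vanishing on $\partial\bD$, the linear map
$\mathcal T:w_{z\bar z}\mapsto w_{zz}$ satisfies
$k\|\mathcal T\|_{L_q\to L_q}<1$. Indeed, its $L_2$ norm is at most $1$ by
the Miranda--Talenti inequality. One interpolates between this and a
Calder\'on--Zygmund estimate.

(B) The $(1/\nu)$-quasiconformal homeomorphisms $\psi$ of $\bC$ with
$\psi(0)=0$ and $\max_{\bar\bD}|\psi|=1$ form a compact family under locally
uniform convergence. On each bounded set these maps and their inverses are
uniformly bounded in $C^\nu$ and in $W^1_q$. See \cite[Chapters 3 and 5]{AIM}.

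\begin{lemma}\label{planar}
There are a real-valued $w\in W^2_q(\bD)$ and nonnegative functions $E,g$ on
$\bar\bD$ such that
\begin{gather}
|w-v_0|\le2E,\qquad|w_{z\bar z}|\le k|w_{zz}|+g\ \text{ a.e.},\qquad
|Dw|\le N\Lambda^4M,\label{w}\\
E(z)/|z|+|z|g(z)\le N\Lambda^4\big(m(z)+M|z|^{\Lambda^2-1}\big),
\qquad E(0)=0 .\label{Eg}
\end{gather}
\end{lemma}

\begin{proof}
Take a smooth partition of unity $\{\eta_j\}$ on $\bar\bD\setminus\{0\}$,
subordinate to disks $|z-b_j|<\rho|b_j|$ with bounded overlap and with
$|D^i\eta_j|\le N(\rho|b_j|)^{-i}$ for $i=1,2$. Let $m_j$ be the supremum of
$D_3v(z,s)$ over $z\in\bar\bD$ in the $j$th disk and $|s|\le\rho|z|$. Then
$m_j\le m(z)$ wherever $\eta_j(z)\ne0$. On the cone
$\mathcal C=\{|z|\le1,\ |s|\le\rho|z|\}$ define
\begin{gather*}
E(z)=\rho|z|\sum_jm_j\eta_j(z)+M|z|^{\Lambda^2},\qquad
\Psi(z,s)=2E(z)\Big(1+\frac{s^2}{\rho^2|z|^2}\Big),\\
g(z)=\delta^{-2}\max_{|s|\le\rho|z|}|D^2\Psi(z,s)| ,
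\end{gather*}
with $E$ and $\Psi$ equal to zero at the origin. Direct differentiation gives
\eqref{Eg}. Moreover, $|v(z,s)-v_0(z)|\le E(z)$ in $\mathcal C$, $E>0$ for
$z\ne0$, and $E\ge M\ge|v_0|$ on $\partial\bD$. By \eqref{base} and
\eqref{Eg}, $E=O(|z|^{1+\alpha})$ and $\|g\|_{L_q}\le N\Lambda^4M$.

We solve the problem
\begin{equation}\label{pen}
w_{z\bar z}=\sat\Big(\frac{w-v_0}{E}\Big)\big(k|w_{zz}|+g\big)
\ \text{ in }\bD,\qquad w=0\ \text{ on }\partial\bD .
\end{equation}
Replace $w$ under the sign $\sat$ by a given $\bar w\in C(\bar\bD)$. By (A)
and the contraction principle, the resulting problem has a unique solution,
and $\|w\|_{W^2_q}\le N\|g\|_{L_q}$. By dominated convergence this solution
depends continuously on $\bar w$. Schauder's fixed point theorem yields a
solution of \eqref{pen}. Since $q>2$, it belongs to $C^1(\bar\bD)$, and the
last two inequalities in \eqref{w} hold.

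Suppose that $v_0-w>2E$ somewhere. For small $\eta>0$ and small $\xi\in\bR^2$
put
$$
\phi(z,s)=w(z)+\Psi(z,s)-\eta|z|^2-\xi\cdot z .
$$
At a maximum point of $v-\phi$ over $\mathcal C$ we have $v-w-\Psi>0$. This
excludes $|z|=1$. The function $(v-\phi)(z,0)$ is differentiable at $0$, so a
suitable choice of $\xi$ excludes $z=0$. The case $|s|=\rho|z|>0$ is excluded
too, since $v-\phi$ is smaller there than at $(z,0)$. So the maximum point is
interior to $\mathcal C$, and at this point $v_0-w>\Psi-E\ge E$.

Near it, therefore, $w_{z\bar z}+k|w_{zz}|=-g$. The eigenvalues of the planar
Hessian of $w$ are $2(w_{z\bar z}\pm|w_{zz}|)$, and the choice of $k$ gives
$\cM^+(D^2w)\le-4\delta g$. Also $\cM^+(D^2\Psi)\le3\delta g$. Hence
$\cM^+(D^2\phi)\le-4\delta\eta$ a.e.\ near the maximum point. Since $\cM^+$
is convex, the mollifications of $\phi$ satisfy the same inequality. After
making the maximum strict by a quartic term, we get a contradiction with
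$\cM^+(D^2v)\ge0$. The bound $w-v_0\le2E$ is proved in the same way, with
$-v,-w$ in place of $v,w$.
\end{proof}

Set $f=w_z$. By \eqref{w},
$$
f_{\bar z}=\mu f_z+f_1,\qquad|\mu|\le k,\qquad|f_1|\le g ,
$$
with measurable $\mu$ and $f_1$. Let $\chi$ be a quasiconformal homeomorphism
of $\bD$ onto itself with $\chi_{\bar z}=\mu\chi_z$ and $\chi(0)=0$, extended
to $\bC$ by reflection. It is $(1/\nu)$-quasiconformal. We measure the
distance to the origin by
$$
\omega(z,s)=\max\big(|\chi(z)|,\chi^*(|s|)\big),\qquad
\chi^*(R)=\max_{|z|\le R}|\chi(z)| .
$$
For $\lambda\in(0,1]$ define $R_\lambda$ by $\chi^*(R_\lambda)=\lambda$, and
put
$$
r_\lambda=\max\{|z|:|\chi(z)|\le\lambda\}\le1,\qquad
V_\lambda=\{\omega\le\lambda\}
=\{|\chi|\le\lambda\}\times[-R_\lambda,R_\lambda].
$$
The sets $V_\lambda$ are connected, $V_1=\Sigma_1$, and
$\Sigma_{R_\lambda}\subset V_\lambda\subset\Sigma_{r_\lambda}$. Applying (B)
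to the maps $\chi(R_\lambda z)/\lambda$, we obtain
\begin{gather}
r_\lambda\le NR_\lambda\le NR_{\lambda/2},\label{g1}\\
\omega\le(1+N\rho^\nu)\lambda\quad
\text{within distance $8\rho r_\lambda$ of $V_\lambda$},\label{g2}\\
|x|\le N\omega(x)^\nu\ \text{ in }\Sigma_1,\qquad
\omega\le1-\epsilon^{1/\nu}/N\ \text{ in }\Sigma_{1-\epsilon}.\label{g3}
\end{gather}
For the same reason the function
$b(\zeta)=|\zeta|\,|D\chi^{-1}(\zeta)|/|\chi^{-1}(\zeta)|$ satisfies
\begin{equation}\label{g4}
\int_{\lambda/2<|\zeta|<\lambda}b^q\le N\lambda^2,\qquad0<\lambda\le1 .
\end{equation}

Put $\tau=\Lambda^{1+\nu/8}$. The letter $P$ will denote various quantities
of the form $\exp(N\Lambda^{1-\nu/8})$, with $N$ independent of the exponent
$\beta$ below. Such a quantity dominates $N\Lambda^4$, $\rho^{-3}$,
$N^{N\rho^{-3}}$, and $(1\pm N\rho^\nu)^{\pm2\tau}$. On the other hand,
$P\le M^{-\sigma/4}$ if $M_0$ is small. Observe that
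\begin{equation}\label{tail}
|z|^{\Lambda^2-1}\le P|\chi(z)|^{2\tau}\quad\text{in }\bar\bD .
\end{equation}
Indeed, $|\chi|\ge1-N\rho^\nu$ for $|z|\ge1-\rho$. For $|z|\le1-\rho$ we have
$|\chi|\ge|z|^{N/\rho}$ by \eqref{g3}, and $2N\tau/\rho\le\Lambda^2-1$.

Fix an integer $J\ge2/(\sigma\alpha\nu)$ and let $A=M^{1-\sigma/4}$. Call
$\beta$ admissible if $J\beta-1/2$ is an integer and $\beta\ge\alpha\nu/2$.
Consider the statement
\begin{equation}\label{ind}
|Dv|\le A\omega^\beta\quad\text{in }\Sigma_{1+8\rho}.
\end{equation}
It is trivial outside $\Sigma_1$, where $\omega>1$. By \eqref{base} and
\eqref{g3} it holds for the smallest admissible $\beta$, which does not
exceed $\alpha\nu$.

\begin{lemma}\label{step}
If \eqref{ind} holds for an admissible $\beta\le\tau$, then it holds for
$\beta'=\beta+1/J$.
\end{lemma}

\begin{proof}
Note that $\beta'\le(1+\sigma)\beta\le2\tau$.

\emph{Step 1: the vertical derivative.} Fix $\lambda\in(0,1]$, and let $V'$
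be the closed $4\rho r_\lambda$-neighborhood of $V_\lambda$. Cover $V'$ by at
most $N\rho^{-3}$ balls of radius $\rho r_\lambda$ centered in $V'$. In the
concentric balls of radius $4\rho r_\lambda$ we have
$|Dv|\le\min(M,PA\lambda^\beta)$, by \eqref{g2} and \eqref{ind}. The set $V'$
is connected and $D_3v(0)=0$. Applying Lemma \ref{harnack} along chains of
these balls, we find that in $V'$
$$
D_3v\le P(A\lambda^\beta)^{1+\sigma}\le PM^{1+\sigma/2}\lambda^{\beta'}
\le M\lambda^{\beta'} .
$$
In particular, $m\le M|\chi|^{\beta'}$. Now \eqref{w}, \eqref{Eg}, and
\eqref{tail} give
\begin{equation}\label{err}
g(z)\le PM|\chi(z)|^{\beta'}/|z|,\qquad
|v(z,s)-w(z)|\le PMr_\lambda\lambda^{\beta'}\ \text{ in }V_\lambda .
\end{equation}

\emph{Step 2: the holomorphic part.} The function $\Phi=f\circ\chi^{-1}$ is
continuous and belongs to $W^1_2(\bD)$. By the chain rule
$f_1=(1-|\mu|^2)\overline{\chi_z}\,\Phi_{\bar\zeta}\circ\chi$, so
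$$
|\Phi_{\bar\zeta}(\zeta)|\le PM|\zeta|^{\beta'-1}b(\zeta).
$$
Let $n$ be the integer part of $\beta'$, so that
$\beta'-n\in[1/(2J),1-1/(2J)]$. Define
$$
\Phi_1(\zeta)=\frac{\zeta^{n+1}}{\pi}\int_{\bD}
\frac{\Phi_{\bar\zeta}(\xi)}{\xi^{n+1}(\zeta-\xi)}\,d\xi ,
$$
the integral being with respect to area. Split $\bD$ into dyadic annuli and
use H\"older's inequality and \eqref{g4}. This gives
$$
|\Phi_1(\zeta)|\le PM|\zeta|^{n+1}\int_{\bD}
\frac{|\xi|^{\beta'-n-2}b(\xi)}{|\zeta-\xi|}\,d\xi\le PM|\zeta|^{\beta'} .
$$
The functions $\Phi_1$ and $\Phi$ have the same $\bar\zeta$-derivative. So
$\Phi_0=\Phi-\Phi_1$ is holomorphic in $\bD$, and $|\Phi_0|\le PM$.

\emph{Step 3: $\Phi_0$ vanishes at $0$ to order at least $n+1$.} Otherwise
there are $c_0\ne0$ and an integer $0\le j<\beta'$ such that
$f=(c_0+o(1))\chi^j$ as $z\to0$. With $x_i$ from \eqref{zeros} put
$t_i=4|x_i|$, $\lambda_i=\chi^*(t_i)$, and
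$$
v_i(x)=\frac{v(t_ix)}{t_i\lambda_i^j},\qquad
w_i(z)=\frac{w(t_iz)}{t_i\lambda_i^j},\qquad
\chi_i(z)=\frac{\chi(t_iz)}{\lambda_i}.
$$
Along a subsequence $\chi_i$ converges to a homeomorphism $\chi_\infty$
fixing $0$. Since $w(0)=0$, the $w_i$ converge in $C^1(\bar\bD)$ to a
function $w_\infty$ with $\partial_zw_\infty=c_0\chi_\infty^j$. By
\eqref{err} and \eqref{g1}, $v_i-w_i\to0$ uniformly in $\Sigma_1$.

Lemma \ref{flat}, applied to $v$ in $B_{t_i}$ with $\ell=0$, shows that the
$v_i$ are bounded in $C^{1+\alpha}(B_{1/2})$. So $v_i\to w_\infty$ in
$C^1(B_{1/2})$. By \eqref{zeros}, $Dw_\infty$ vanishes at a limit point of
$z_i/t_i$, and this point is not $0$. But $c_0\chi_\infty^j$ has no zeros
other than possibly $0$. This contradiction proves the claim.

\emph{Step 4: conclusion.} By the Schwarz lemma
$|\Phi_0|\le PM|\zeta|^{n+1}$, and so $|Dw|\le PM|\chi|^{\beta'}$ in $\bD$.
Cover the connected set $\{|\chi|\le\lambda\}$ by at most $N\rho^{-2}$ disks
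of radius $\rho r_\lambda$ centered in it. By \eqref{g2} the oscillation of
$w$ over the part of each disk lying in $\bD$ is at most
$PMr_\lambda\lambda^{\beta'}$. Together with $w(0)=0$ and \eqref{err}, this
gives
\begin{equation}\label{vbound}
|v|\le PMr_\lambda\lambda^{\beta'}\quad\text{in }V_\lambda,\qquad
0<\lambda\le1 .
\end{equation}
Take $x\in\Sigma_1\setminus\{0\}$, and put $\lambda=\omega(x)$ and
$\lambda'=(1+N\rho^\nu)\lambda$ with $N$ from \eqref{g2}. If $\lambda'>1$,
then $|Dv(x)|\le M\le PM\lambda^{\beta'}$. If $\lambda'\le1$, then
$B_{\rho r_\lambda}(x)\subset V_{\lambda'}$. Lemma \ref{flat} applies in this
ball with $\ell=v(x)$, because $M\le\varepsilon_0$. By \eqref{vbound} and
\eqref{g1} it again gives $|Dv(x)|\le PM\lambda^{\beta'}$. Finally,
$PM\le A$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{decay}]
By Lemma \ref{step}, \eqref{ind} holds for some $\beta\ge\tau$. By
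\eqref{g3}, in $\Sigma_{1-\epsilon}$ we have
$$
|Dv|\le\exp(-\tau\epsilon^{1/\nu}/N)=\exp(-\Lambda^{1+\nu/16}/N)\le M^2
$$
if $M_0$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{liou}}

By Lemma \ref{stat}, $u$ is independent of $t$ and solves \eqref{ell}. If
$d<3$, we add dummy variables and add the Laplacian in these variables to
$F$. So let $d=3$ and suppose that $u$ is not affine. Dividing by the
Lipschitz constant, which only changes $K$, we may assume that this constant
is $1$. By Lemma \ref{flat}, the set $\cR$ of points of differentiability of
$u$ is open and $u\in C^1(\cR)$.

\emph{Step 1: attaining the maximal slope.} The quantity
$$
\varphi(x,r)=r^{-1}\inf_{\ell\text{ affine}}\ \sup_{B_r(x)}|u-\ell|
$$
is continuous in $r$ and tends to $0$ as $r\downarrow0$ for $x\in\cR$. It is
at least $\varepsilon_0$ for all large $r$, since otherwise Lemma \ref{flat}
with $r\to\infty$ would show that $u$ is affine. Take $x_n\in\cR$ with
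$|Du(x_n)|\to1$, and $r_n$ with $\varphi(x_n,r_n)=\varepsilon_0/2$.

A subsequence of $(u(x_n+r_nx)-u(x_n))/r_n$ converges locally uniformly, and
by Lemma \ref{flat} in $C^1(B_{1/2})$. The limit solves an equation of type
\eqref{ell} and has $\varphi(0,1)=\varepsilon_0/2$, so it is not affine. Call
it $u$ again. After a rotation,
$$
|Du|\le1,\qquad0\in\cR,\qquad Du(0)=e:=(0,0,1).
$$
Write $x=(x',x^3)$ and
$$
Z=\{x\in\cR:Du(x)=e\}=\{x\in\cR:D_3u(x)=1\}.
$$
By Lemma \ref{segment}, the endpoints of any open vertical segment lying in
$Z$ belong to $Z$. By the same lemma with $h\to\infty$, if $Z$ contains a
vertical ray, then $u$ is affine. So it suffices to find such a ray.

\emph{Step 2: the component $\Gamma$ of $Z$ containing $0$ is not compact.}
Suppose that it is. Since $Z$ is locally compact, $\Gamma$ lies in a compact,
relatively open subset of $Z$. A small neighborhood $O$ of this subset is a
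bounded open set with $0\in O$, $\bar O\subset\cR$, and $D_3u<1$ on
$\partial O$. For $\eta,A>0$ maximize
$$
u(x)-u(y)-h+\eta(h+h^2)-A|x'-y'|^2,\qquad h=x^3-y^3,
$$
over the compact set of pairs with $h\ge0$ and $[y,x]\subset\bar O$. Testing
with $y=0$ and $x=he$ for small $h$ shows that the maximum is at least a
positive number independent of $A$.

As $A\to\infty$, the maximizing pairs converge along a subsequence to a pair
with $x'=y'$ and $h>0$. The mean value of $1-D_3u$ over the limit segment is
at most $\eta(1+\diam O)$. On the other hand, $1-D_3u$ is nonnegative in
$\bar O$ and bounded away from zero near $\partial O$. So its mean value over
any segment in $\bar O$ which meets $\partial O$ is bounded below by a
positive constant. Hence for small $\eta$ the limit segment lies in $O$. Then
for some large $A$ the maximum is an unconstrained local maximum. Lemma
\ref{double} gives $-2\eta\ge0$, which is false.

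\emph{Step 3: the direction of $Z$.} For $x_0\in Z$ the function
$x^3-u(x_0+x)+u(x_0)$ solves an equation of type \eqref{ell} and is
nondecreasing in $x^3$. By Theorem \ref{uc}, either $x_0$ belongs to the
interior $Z^\circ$ of $Z$, or
\begin{equation}\label{tang}
|x'-x_0'|=o(|x-x_0|)\quad\text{as }x\to x_0,\ x\in Z .
\end{equation}

Suppose first that $Z^\circ$ contains a closed ball $\bar B$. Assume that
there is a smallest $s>0$ with $\bar B+se\not\subset Z^\circ$. Each point of
$\bar B+se$ is an endpoint of a vertical segment in $Z$, so
$\bar B+se\subset Z$. Then \eqref{tang} fails at each point of this ball, and
$\bar B+se\subset Z^\circ$ after all. Thus there is no such $s$, and $Z$
contains a vertical ray.

If $Z^\circ$ is empty, \eqref{tang} holds at all points of $Z$. Then $Z$ is a
countable union of sets on which $|x'-y'|\le|x^3-y^3|$. Each of them is the
graph of a Lipschitz function of $x^3$, defined on a subset of $\bR$, whose
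derivative along that subset is zero. Therefore the projections of $Z$ on the
$x^1$- and $x^2$-axes have measure zero. Being connected, $\Gamma$ is an
interval of the $x^3$-axis. By Step 2 it is not a point, so it contains its
finite endpoints. By Step 2 again it is unbounded, and we have a vertical ray
in this case as well. \qed

\section{Proofs of Theorems \ref{main} and \ref{all} and of Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
We claim that there are $R\ge1$ and $\theta_0\in(0,\varepsilon_0/2]$,
depending only on $d,\delta,K,\gamma,L$, with the following property. If
$\bar F\in\cF$, $v\in\cS(\bar F,\theta_0,\theta_0)$ in $Q_R$, and
$|Dv|\le L$, then $|v-\ell|\le\varepsilon_0/2$ in $Q_1$ for some affine
$\ell(x)$. If not, take counterexamples with $R\to\infty$, $\theta_0\to0$,
and $v(0,0)=0$. By Lemma \ref{time} and the compactness of $\cF$, a
subsequence converges locally uniformly to a Lipschitz solution of an
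equation \eqref{aut} in $\bR^{d+1}$. This limit is affine by Theorem
\ref{liou}, a contradiction.

Now let $v$ be as in the theorem. Test functions have gradients of length at
most $L$ at contact points, so there $|G|\le k:=K_0(1+L^2)$. Lemma \ref{time}
gives a modulus of continuity for $v$. Consequently there is $r>0$, depending
only on the listed data, such that $rk\le\theta_0$ and, for every
$(t_0,x_0)\in Q_{1/2}$,
$$
v\in\cS(\bar F,\theta_0,k)\ \text{ in }Q_{Rr}(t_0,x_0)\subset Q_1,\qquad
\bar F=F(v(t_0,x_0),\cdot,\cdot,t_0,x_0).
$$
By \eqref{scale}, the claim, and Lemma \ref{flat}, we have
$[v]_{C^\kappa(Q_{r/2}(t_0,x_0))}\le Nr^{-\alpha}$. A covering argument gives
the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
By Theorem \ref{main} it suffices to bound the Lipschitz constant of $v$ in
$Q_{3/4}$. Here $N$ may also depend on $K_0$ and $\sup|v|$.

In any cylinder, the functions $1-\exp(-K_0(v-\inf v)/\delta)$ and
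$1-\exp(-K_0(\sup v-v)/\delta)$ are nonnegative and satisfy
$\partial_tw+\cM^-(D^2w)\le N$. The weak Harnack inequality gives, in the
usual way, $|v(t,x)-v(t,y)|\le N|x-y|^a$ in $\bar Q_{7/8}$, with
$a\in(0,1)$ depending on the same data.

We continue by the method of Ishii and Lions \cite{IL}. Put
$\beta=a\gamma/4$ and $\psi(r)=r-r^{1+\beta}/4$. For $(t_0,x_0)\in Q_{3/4}$
and large $L$ consider
$$
v(t,x)-v(t,y)-L\psi(|x-y|)-|x-x_0|^2-|y-x_0|^2-(t-t_0)^2
$$
for $(t,x),(t,y)\in\bar Q_{7/8}$. Suppose that its maximum is positive. At a
maximum point $r:=|x-y|>0$ and
$$
Lr+|x-x_0|^2+|y-x_0|^2+(t-t_0)^2\le Nr^a .
$$
So $r\to0$ as $L\to\infty$, and the point is interior. The parabolic theorem
on sums, with its parameter equal to a small multiple of $r/L$, gives jets
$(b_1,p,X)$ at $(t,x)$ and $(b_2,q,Y)$ at $(t,y)$ such that
$$
|b_1-b_2|\le N,\quad|p|+|q|\le NL,\quad|p-q|\le Nr^{a/2},\quad|Y|\le NL/r .
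$$
Moreover, $X-Y\le4I$, and $X-Y$ has an eigenvalue not exceeding
$4-Lr^{\beta-1}/N$. Subtract the two viscosity inequalities and use
Assumption \ref{as}, \eqref{holder}, and $L^2\le NLr^{a-1}$. We obtain
$$
Lr^{\beta-1}\le N\big(1+Lr^{2\beta-1}+Lr^{a-1}\big),
$$
which is impossible for large $L$. So the maximum is nonpositive. Taking
$t=t_0$, and $x=x_0$ or $y=x_0$, gives the Lipschitz bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $g_n\to g$ uniformly, with $g_n$ smooth. We use
\cite[Theorem 6.1]{Kr2}, as quoted in \cite[Theorem 4.1]{Kr}. It provides a
convex, positively homogeneous, uniformly elliptic operator
$\mathcal P(D^2v)$ such that the equation
$$
\partial_tv_n+\max\big(F+G,\ \mathcal P(D^2v_n)-n\big)=0
$$
with data $g_n$ has a solution belonging to $W^{1,2}_p(\Pi)$ for all finite
$p$. These are viscosity solutions. They also satisfy linear uniformly
parabolic equations with free terms bounded by $\sup|G|$, so they are bounded
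and equicontinuous in $\bar\Pi$. A limit of a subsequence is a viscosity
solution of \eqref{eq} with data $g$, and Theorem \ref{all} applies to it.

(ii) By Theorem \ref{all}, $v$ is a viscosity solution of a linear equation
whose coefficients $a^{ij}(v,Dv,t,x)$ and free term $G(v,Dv,t,x)$ are locally
H\"older continuous. In a small cylinder $v$ coincides, by the maximum
principle, with the classical solution having the same boundary values.

(iii) Approximate $a$ and $G$ locally uniformly by smooth functions which
keep the ellipticity constant and the bound, and are equal to $I$ and $0$ for
large $|u|+|p|$. The approximate problems are classically solvable
\cite[Chapter 15]{GT}, and their solutions are bounded and equicontinuous in
$\bar\Omega$ \cite[Chapter 9]{GT}. A limit of a subsequence is a viscosity
solution, and it is classical by (ii).
\end{proof}

\section{Proof of Theorem \ref{counter}}

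Put $r=(|y|^2+|z|^2)^{1/2}$ and $\varphi=U/r\in[-1,1]$. For $r>0$ we have
$$
D_yU=(2-\varphi)\frac yr,\qquad D_zU=-(2+\varphi)\frac zr,\qquad
\Delta U=-\frac{5\varphi}r .
$$
Since $|y|^2/r^2=(1+\varphi)/2$, it follows that
$$
2|D_yU|^2=4-3\varphi^2+\varphi^3,\qquad2|D_zU|^2=4-3\varphi^2-\varphi^3 .
$$
Thus $|DU|\le2$, and $\varphi$ can be recovered from the gradient:
$$
\varphi=\big(|D_yU|^2-|D_zU|^2\big)^{1/3}.
$$
Also $|D_yU|\ge1$ if $\varphi\ge0$, and $|D_zU|\ge1$ if $\varphi\le0$. Let
$\perp$ denote rotation through a right angle in $\bR^2$. The vectors
$(y^\perp,0,0)$ and $(0,z^\perp,0)$, when nonzero, are eigenvectors of $D^2U$
with eigenvalues $(2-\varphi)/r$ and $-(2+\varphi)/r$. In particular,
$D^2U\ne0$ for $r>0$.

For $p=(p_y,p_z,p'')$ with $|p|\le2$ define
\begin{gather*}
\psi=\sat\big((|p_y|^2-|p_z|^2)^{1/3}\big),\qquad
\tau_1=(p_y^\perp,0,0),\qquad\tau_2=(0,p_z^\perp,0),\\
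a(p)=I+\frac{5\psi_+}{2-\psi}\,\frac{\tau_1\otimes\tau_1}{\max(1,|p_y|^2)}
+\frac{5\psi_-}{2+\psi}\,\frac{\tau_2\otimes\tau_2}{\max(1,|p_z|^2)},
\end{gather*}
where $\psi_\pm=\max(\pm\psi,0)$. For $|p|>2$ set $a(p)=a(2p/|p|)$. Then
$a\in C^{1/3}(\bR^d)$, $I\le a\le6I$, and for $r>0$
$$
a^{ij}(DU)D_{ij}U=(-5\varphi+5\varphi_+-5\varphi_-)/r=0 .
$$
We have $U=|y|$ for $z=0$ and $U=-|z|$ for $y=0$. Hence no smooth function
touches $U$ from either side at a point with $r=0$. So $U$ is a viscosity
solution in $\bR^d$, and it is not differentiable where $r=0$.

Let $v\in C(\bar\Omega)$ be a viscosity solution equal to $U$ on
$\partial\Omega$, and suppose that $v>U$ somewhere. For large $A$ the
function $v(x)-U(\xi)-A|x-\xi|^2$ attains its maximum over
$\bar\Omega\times\bR^d$ at a point $(x_0,\xi_0)$ with $x_0\in\Omega$. Then
$U$ is touched from below at $\xi_0$. So $U$ is smooth near $\xi_0$,
$DU(\xi_0)=2A(x_0-\xi_0)$, and $S:=D^2U(\xi_0)\ne0$. For $\lambda>0$ put
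$$
\xi(x)=\xi_0+(I-\lambda S)(x-x_0),\qquad\phi(x)=U(\xi(x))+A|x-\xi(x)|^2 .
$$
The difference $v-\phi$ has a maximum at $x_0$, where
$$
D\phi=DU(\xi_0),\qquad D^2\phi=S-2\lambda S^2+O(\lambda^2).
$$
For small $\lambda$ this gives $a^{ij}(D\phi)D_{ij}\phi<0$ at $x_0$, which
contradicts the subsolution property. Hence $v\le U$, and in the same way
$v\ge U$.

In the parabolic case subtract in addition $\eta/t$ with small $\eta>0$, so
that the maximum is attained for $0<t<T$. The test function $\phi+\eta/t$ has
negative time derivative, and the same contradiction results. \qed

\end{document}
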